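\documentclass{amsart}
\usepackage{amssymb}

\title{Perturbed Basins of Degenerate Attracting Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
Let $F$ be a holomorphic map of $\CC^k$ with an attracting fixed point, where $F$ need not be invertible. If zero is at most a simple eigenvalue at that point, then every sequence of automorphisms close to $F$ has a basin of attraction biholomorphic to $\CC^k$. No lower bound on the contraction is needed, and the condition on the eigenvalues is optimal. For a double zero eigenvalue we construct a basin that is an Oka manifold but is not biholomorphic to $\CC^2$. So a non-autonomous basin need be neither $\CC^2$ nor a Short $\CC^2$.
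\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following question.

\begin{question}\label{question}
Let $k\ge2$ and let $f_1,f_2,\ldots$ be automorphisms of $\CC^k$. Suppose that for some $b<1$ we have $\|f_n(z)\|\le b\|z\|$ for all $n$ and all $z$ in the unit ball $\B$. When is the basin of attraction biholomorphic to $\CC^k$?
\end{question}

We write $f(n)=f_n\circ\cdots\circ f_1$. The \emph{basin of attraction} consists of the points $z$ with $f(n)(z)\to0$. Following Peters \cite{pe}, we also allow maps that move the origin but are close to a map $F$ with an attracting fixed point at $0$. The basin is then $\bigcup f(n)^{-1}(\mathcal N)$, where $\mathcal N$ is a small ball, in a suitable norm, on which $F$ is a contraction.

Peters extended the classical theorem on attracting automorphisms (see \cite{rr}) as follows.

\begin{theorem}[\cite{pe}]\label{peters}
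Let $F$ be an automorphism of $\CC^k$ with an attracting fixed point at $0$. There is an $\epsilon>0$ such that every sequence of automorphisms with $\|f_n-F\|<\epsilon$ on $\B$ has a basin biholomorphic to $\CC^k$.
\end{theorem}

His motivation was Bedford's conjecture on stable manifolds. The survey \cite{survey} describes the later partial results. The conjecture is the subject of the following theorem of Bera and Verma.

\begin{theorem}[\cite{bv}]\label{bv}
If $0<a<b<1$ and the automorphisms $f_n$ satisfy $a\|z\|\le\|f_n(z)\|\le b\|z\|$ on $\B$, then their basin is biholomorphic to $\CC^k$.
\end{theorem}

The lower bound cannot simply be dropped. Forn{\ae}ss \cite{fo} showed that the basin of the maps $(x^2+a_ny,\,a_nx)$, with $|a_{n+1}|\le|a_n|^2$ and $0<|a_n|<1$, carries a bounded non-constant plurisubharmonic function. Such a basin is called a \emph{Short $\CC^2$}. The closest work to ours is the recent theorem of Boc Thaler, who lets the lower bound decay together with the upper bound.

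\begin{theorem}[\cite{bt}]\label{bt}
Let automorphisms of $\CC^2$ satisfy $a_n\|z\|\le\|f_n(z)\|\le b_n\|z\|$ on $\B$, with $b_n\le b<1$ and $b_n^m<a_n$ for a fixed $m$. Then the basin is not a Short $\CC^2$. If also $b_1\cdots b_{n-1}\le b_n^m$ for all large $n$, then it is biholomorphic to $\CC^2$.
\end{theorem}

Our main result determines the linear parts for which Theorem \ref{peters} holds with no lower bound at all.

\medskip
\noindent{\bf Main Theorem.} \emph{Let $A$ be a $k\times k$ matrix, $k\ge2$, whose eigenvalues lie in the open unit disc. The following are equivalent.
\begin{enumerate}
\item[(i)] Zero has algebraic multiplicity at most one as an eigenvalue of $A$.
\item[(ii)] For every holomorphic $F:\B\to\CC^k$ with $F(0)=0$ and $F'(0)=A$ there is an $\epsilon>0$ such that every sequence of automorphisms with $\|f_n-F\|<\epsilon$ on $\B$ has a basin biholomorphic to $\CC^k$.
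\end{enumerate}}
\medskip

For example, the basin of the maps $(x/2+x^2+a_ny,\,x)$ is biholomorphic to $\CC^2$ for all small $a_n\neq0$, however fast they tend to zero. This is covered by none of the theorems above.

When (i) fails, (ii) fails through a bounded plurisubharmonic function, as in the example of Forn{\ae}ss. One would like this to be the only obstruction, since that would answer Question \ref{question}. Boc Thaler \cite{bt} asks whether every such basin in $\CC^2$ is either $\CC^2$ or a Short $\CC^2$. Our second result shows that it is not, and that even the Oka property does not characterize $\CC^2$ among basins.

\begin{theorem}\label{exotic}
For every $b\in(0,1)$ there are automorphisms $f_1,f_2,\ldots$ of $\CC^2$ with $\|f_n(z)\|\le b\|z\|$ on $\B$ whose basin $\Omega$ is an Oka manifold and is not biholomorphic to $\CC^2$. The maps $f_n$ converge on $\B$ to a nilpotent linear map.
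\end{theorem}

Any two points of a connected Oka manifold lie on an entire curve. Hence every plurisubharmonic function on $\Omega$ that is bounded above is constant. The domain $\Omega$ is also contractible and Stein. A contractible Stein Oka manifold of dimension four that is not Euclidean space was recently found in \cite{adgwx}, by a symplectic argument. We know of no earlier example in dimension two.

We do not obtain a criterion that settles Question \ref{question} for every sequence. In particular we do not decide whether $b_n^m<a_n$ alone suffices in Theorem \ref{bt}, nor which complex structures occur in the quadratic family of Forn{\ae}ss.

Section 2 fixes notation and states Theorem \ref{split}, from which the Main Theorem is deduced in Section 3. Theorem \ref{split} is proved in Section 4. Section 5 explains the idea behind Theorem \ref{exotic} and proves its key lemma. Section 6 completes the proof.

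\section{Preliminaries}

We write $\Delta(r)$ for the disc of radius $r$ about $0$, and $\Delta=\Delta(1)$. Points of $\CC^k$ are written $(x,y)\in\CC^{k-1}\times\CC$, and $P_r=\{\|x\|<r,\ |y|<r\}$.

Let $f_n:U\to U$ be injective holomorphic maps of a neighborhood of $0$ that fix $0$ and contract uniformly. Their \emph{abstract basin} \cite{fs} is the direct limit of $U\to U\to\cdots$. Its points are the orbits $(p_m)_{m\ge n}$, identified when they eventually agree. It does not change when $U$ is shrunk, and for automorphisms it is the usual basin. The basin of such a sequence of automorphisms is an increasing union of Runge domains biholomorphic to the ball. It is therefore Stein and contractible.

We use the theorem of Anders\'en and Lempert \cite{al}: \emph{for $k\ge2$, a biholomorphic map from a ball in $\CC^k$ onto a Runge domain is a locally uniform limit of automorphisms of $\CC^k$.}

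The next theorem says that the rate of contraction in one dominated direction has no effect on the basin.

\begin{theorem}\label{split}
Let $0\le\mu<a\le b<1$. There are $\eta_0,C>0$ with the following property. Let $L_n(x,y)=(A_nx,\mu_ny)$ be linear maps with $a\|x\|\le\|A_nx\|\le b\|x\|$ and $|\mu_n|\le\mu$. Let $f_n$ be automorphisms fixing $0$ with $\|f_n-L_n\|\le\eta\le\eta_0$ on $\B$. Then their basin is biholomorphic to the basin of a sequence of automorphisms $G_n$ that fix $0$ and satisfy $\|G_n(x,y)-(A_nx,ay)\|\le C\eta$ on $\B$.
\end{theorem}

For small $\eta$ the maps $G_n$ satisfy the hypothesis of Theorem \ref{bv}, by the Schwarz lemma. This gives the following corollary, which is the only statement below that uses \cite{bv}.

\begin{corollary}
If $\eta$ is small enough, the basin in Theorem \ref{split} is biholomorphic to $\CC^k$.
\end{corollary}

\section{Proof of the Main Theorem}

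Assume (i). Choose linear coordinates in which $\|A\|<1$. If $A$ is singular, arrange also that $A(x,y)=(A'x,0)$ with $A'$ invertible. The points $p_n=f(n)(0)$, with $p_0=0$, satisfy $\|p_n\|=O(\epsilon)$. The basin consists of the points whose orbits are asymptotic to $(p_n)$. Up to a dilation it is therefore the basin of the maps
$$
\tilde f_n(z)=\epsilon^{-1}\bigl(f_n(p_{n-1}+\epsilon z)-p_n\bigr).
$$
These fix $0$. By the Cauchy estimates $\tilde f_n'=A+O(\epsilon)$ on $\B$, so $\tilde f_n=A+O(\epsilon)$ on $\B$.

If $A$ is invertible, we apply Theorem \ref{peters} to the automorphism $A$. Otherwise we apply Theorem \ref{split} with $A_n=A'$ and $\mu=0$, and then Theorem \ref{peters} to the automorphism $(A'x,ay)$. This proves (ii).

Now suppose that (i) fails. We show that (ii) fails for $F=A$, by the argument of Forn{\ae}ss \cite{fo}. In Jordan coordinates $(z_1,\ldots,z_q,w)$, with $q\ge2$, we have
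$$
A(z,w)=(0,\sigma_1z_1,\ldots,\sigma_{q-1}z_{q-1},A'w),
$$
where $\sigma_j\in\{0,1\}$ and $A'$ is invertible. For small $s,\theta>0$ put $\sigma_j'=\max(\sigma_j,s)$ and
$$
f_n(z,w)=\bigl(sz_1^2+\theta^{2^n}z_q,\ \sigma_1'z_1,\ldots,\sigma'_{q-1}z_{q-1},\ A'w\bigr).
$$
These are automorphisms, as close to $A$ as we wish.

Let $\xi_n$ be $s$ times the first component of $f(n)$, and let $M_n=\max(|\xi_n|,\theta^{2^n})$. On a compact subset of the basin we have $M_n\le1$ and $M_n\le2M_{n-1}^2$ for all large $n$. So the functions $2^{-n}\log(2M_n)$ eventually decrease there. Their limit $u$ is plurisubharmonic on the basin, with $\log\theta\le u\le0$ and $u(0)=\log\theta$.

Fix $r>0$ so small that $p=(r,0,\ldots,0)$ lies in the basin for all small $s$ and $\theta$. The orbit of $p$ has non-negative coordinates, so $\xi_n(p)\ge(sr)^{2^n}$ and $u(p)\ge\log(sr)$. If $\theta<sr$, then $u$ is bounded and non-constant. The basin is then not biholomorphic to $\CC^k$. \qed

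\section{Proof of Theorem \ref{split}}

The tools are classical: an invariant cone field, and the Koebe limit along its leaves. Implied constants depend only on $k,a,b,\mu$. After a dilation we may assume that $f_n=L_n+O(\eta)$ on $P_9$. We shrink the radius to estimate derivatives. Let $\Omega$ be the basin.

\medskip\noindent\emph{Step 1: reduction to skew products.}
Write $f_n'(p)=\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{smallmatrix}\right)$ in block form. For holomorphic $v:P_8\to\CC^{k-1}$ with $\|v\|\le1$, put
$$
(\Gamma_nv)(p)=(\mathsf A-v\mathsf C)^{-1}(v\mathsf D-\mathsf B),
$$
where $v$ on the right is evaluated at $f_n(p)$. Then $f_n'(p)$ sends $(\Gamma_nv(p),1)$ to a multiple of $(v(f_n(p)),1)$. In the supremum norm $\Gamma_n$ has Lipschitz constant at most $\mu/a+O(\eta)<1$, and $\Gamma_n0=O(\eta)$. Hence there are holomorphic maps $v_n=O(\eta)$ with $v_{n-1}=\Gamma_nv_n$ for all $n\geq1$.

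Solve $\partial_y\sigma_n=v_n(\sigma_n,y)$ with $\sigma_n(x,0)=x$, and put $h_n(x,y)=(\sigma_n(x,y),y)$. Then $h_n(0)=0$ and $h_n=\mathrm{id}+O(\eta)$ on $P_7$. The map $h_n^{-1}f_nh_{n-1}$ is injective on $P_4$ and preserves the vertical direction. It therefore has the form
$$
\hat f_n(x,y)=(g_n(x),k_n(x,y))=L_n(x,y)+O(\eta).
$$
The abstract basin of these maps is $\Omega$. Let $\Omega'$ be the abstract basin of the maps $g_n$.

\medskip\noindent\emph{Step 2: $\Omega$ is an affine line bundle over $\Omega'$.}
For $(x,y)\in P_1$ and $m\ge n$, let $y_m(x,y)$ be the last component of $\hat f_m\circ\cdots\circ\hat f_{n+1}(x,y)$. Put
$$
\varphi_{n,m}(x,y)=\frac{y_m(x,y)-y_m(x,0)}{\partial_yy_m(x,0)}.
$$
Each $k_m(x,\cdot)$ is univalent on $\Delta(2)$. The Koebe distortion theorem needs no lower bound on the derivative, and it gives
$$
\varphi_{n,m+1}/\varphi_{n,m}=1+O\bigl(|y_m(x,y)-y_m(x,0)|\bigr)=1+O(\theta^{m-n}),
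$$
where $\theta=\mu+O(\eta)<1$. So $\varphi_{n,m}$ converges on $P_1$ to a holomorphic function $\varphi_n$. Each $\varphi_n(x,\cdot)$ is univalent on $\Delta$, with value $0$ and derivative $1$ at the origin.

For each $x$, the functions $\varphi_{n,m}\circ\hat f_n$ and $\varphi_{n-1,m}$ of $y$ are affinely related. In the limit
$$
\varphi_n(\hat f_n(x,y))=\alpha_n(x)\varphi_{n-1}(x,y)+\tau_n(x),
$$
with $\tau_n=\varphi_n(\hat f_n(x,0))$ and $\alpha_n=(\partial_y\varphi_n)(\hat f_n(x,0))\,\partial_yk_n(x,0)\ne0$. Since $k_n(x,0)=O(\eta)$, the distortion theorem gives $\tau_n=O(\eta)$ and $|\alpha_n|\le\mu+O(\eta)$.

The direct limit of the maps $(x,w)\mapsto(g_n(x),\alpha_n(x)w+\tau_n(x))$ of $\{\|x\|<1\}\times\CC$ is an affine line bundle $\mathcal A$ over $\Omega'$. The maps $(x,\varphi_n)$ define an injective holomorphic map $\Omega\to\mathcal A$. Every orbit in $\mathcal A$ eventually has $|w|<1/4$. By the Koebe one-quarter theorem the map is onto.

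\medskip\noindent\emph{Step 3: the bundle is trivial.}
The product $\Omega'\times\CC$ is the abstract basin of $\tilde g_n(x,y)=(g_n(x),ay)$. For small $\eta$ these maps are $C^2$-close to $(A_nx,ay)$, so they send $2\B$ biholomorphically onto convex domains. By the Anders\'en--Lempert theorem there are automorphisms $G_n$, fixing $0$, with $\|G_n-\tilde g_n\|\le\eta(a/8)^n$ on $\frac32\B$. Both $G_n^{-1}$ and $\tilde g_n^{-1}$ are $(2/a)$-Lipschitz on a fixed ball about $0$.

Given an orbit $(p_m)$ of the maps $\tilde g_n$, the limit
$$
p_m'=\lim_{l\to\infty}G_{m+1}^{-1}\circ\cdots\circ G_l^{-1}(p_l)
$$
exists for large $m$, because consecutive terms differ by at most $(2/a)^{l-m}\eta(a/8)^l$. It defines an orbit of the maps $G_n$ with $\|p'_m-p_m\|=O((a/8)^m)$. There is only one such orbit, since distinct orbits approach each other no faster than $(a/2)^m$. The construction is holomorphic, and it is symmetric in the two sequences. Thus $\Omega'\times\CC$ is biholomorphic to the basin of the maps $G_n$.

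It follows that $\Omega'$ is Stein and contractible. Every affine line bundle over such a manifold is trivial, so $\Omega\cong\Omega'\times\CC$. \qed

\section{Main Ideas of Theorem \ref{exotic}}

In an Oka manifold every disc can be approximated by entire curves. We construct a basin containing an embedded disc that cannot be approximated by \emph{injective} entire curves. This is impossible in $\CC^2$.

Injectivity enters through the ratio formed by three disjoint sheets of a curve. This ratio omits $0$ and $1$, so Montel's theorem applies to it, as in the $\lambda$-lemma \cite{mss}.

Let $X$ be a non-constant holomorphic function on a disc. Let $T(X)$ be the set of triples $(t_1,t_2,t_3)$ of distinct non-critical points with $X(t_1)=X(t_2)=X(t_3)$. It is a Riemann surface, possibly empty or disconnected, with local coordinate $X(t_1)$. For a function $Y$ we write
$$
[Y]=\frac{Y(t_3)-Y(t_1)}{Y(t_2)-Y(t_1)}.
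$$

\begin{defin}
Let $R\ge1$. An injective holomorphic map $(X,Y):\Delta\to\CC^2$ with $X$ non-constant is \emph{$(R,M)$-admissible} if the following two conditions hold.
\begin{enumerate}
\item $X$ extends holomorphically to $\Delta(R)$ with $|X|\le M$.
\item For this extension, $[Y]$ extends from $T(X)\cap\Delta^3$ to a holomorphic map $T(X)\to\CC\setminus\{0,1\}$.
\end{enumerate}
\end{defin}

If $(X,Y)$ extends to an injective map on $\Delta(R)$ with $|X|\le M$, then it is $(R,M)$-admissible. The advantage of admissibility is that it passes to limits in which $Y$ is not controlled.

Each of our automorphisms replaces the first coordinate $x$ by roughly $X=e^{d\phi(x)}$, with $d$ large. We show that an admissible extension of $X$ has no zeros on a slightly smaller disc. Taking a logarithm then recovers an admissible extension of $x$, so the new map gains almost nothing for injective curves.

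To exclude zeros we need three sheets that leave $\Delta$ together, wind around zeros, and return together. Since $X$ is not proper, sheets may escape through the boundary. We find three that do not by lifting one Brownian path to many sheets. We use the conformal invariance of Brownian motion \cite{mp}. We also use Beurling's projection theorem \cite[Chapter III]{gm}: \emph{for a compact set $E$ in a disc centered at $0$, the probability of hitting $E$ from $t$ before leaving the disc is at least that of hitting $\{|s|:s\in E\}$ from $-|t|$.}

\begin{lemma}\label{twist}
Let $1\le r<R'$. Let $\mathcal Z$ be a compact family of holomorphic functions $z$ on $\Delta$ with $z(0)=0$ and $z'(0)\ne0$. There are $\rho\in(0,1)$ and $d_0$ such that every $z\in\mathcal Z$ is injective on $\Delta(\rho)$ and the following holds for $d\ge d_0$.

Suppose that $X$ is holomorphic on $\Delta(R')$, that $|X|\le e^{4d}$, and that $X=e^{dz}$ on $\Delta$ for some $z\in\mathcal Z$. Suppose that $X$ has a zero in $\Delta(r)$. Then there is a path $(t_1,t_2,t_3)$ in $T(X)$, avoiding the zeros of $X$ and with both ends in $\Delta(\rho)^3$, such that the continuation of $z=\frac1d\log X$ along $t_\nu$ ends in $z+2\pi ik_\nu/d$. Here the integers $k_1,k_2,k_3$ are non-zero and have the same sign.
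\end{lemma}

\begin{proof}
By compactness we can choose $\rho$ and $m>0$ such that on $\Delta(\rho)$ every $z\in\mathcal Z$ is injective with $|z|\le1$ and $|z'|\ge m$. Then $z(\Delta(\rho/2))$ contains a fixed disc about $0$. Fix $r<r_1<r_2<R'$ and let $U=\Delta(r_2)$. The zeros and critical points of $X$ in $\overline U$ are finite in number, so Brownian motion almost surely avoids them.

Consider a path in $U$ that starts in $\Delta(\rho/2)$ and avoids the zeros. Continue $z$ along it as a branch $\zeta$ of $\frac1d\log X$. We call the path \emph{twisted} at a given time if it then lies in $\Delta(\rho)$ and $\zeta\ne z$.

\medskip\noindent\emph{Claim.} There is a $\kappa>0$, depending only on $\rho,r,r_1,r_2$, such that Brownian motion started in $\Delta(\rho/2)$ and killed on $\partial U$ is twisted for an expected total time of at least $\kappa$.
\medskip

For $\rho/2<|t|<r_2$, the probability of reaching $\overline{\Delta(\rho/2)}$ from $t$ before leaving $U$ is $\omega(t)=\log(r_2/|t|)/\log(2r_2/\rho)$. Suppose $X(t)\ne0$, and let $\zeta$ be a value of $\frac1d\log X(t)$. Let $h(t,\zeta)$ be the probability of reaching that disc along a path on which the continuation of $\zeta$ arrives at $z$. Then $\sum_\zeta h(t,\zeta)=\omega(t)$. Along any local branch $\zeta(t)$, the function $h(t,\zeta(t))$ is harmonic.

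Let $E$ be the set of $t$ in the annulus $r\le|t|\le r_1$ such that either $X(t)=0$, or $h(t,\zeta)\le\omega(t)/2$ for all $\zeta$. This set is compact. At every other point of the annulus exactly one value $\zeta$ has $h(t,\zeta)>\omega(t)/2$, and this value is a continuous branch of $\frac1d\log X$. But $X$ has a zero in $\Delta(r)$. By the argument principle, $E$ must meet every circle $|t|=s$ with $r\le s\le r_1$.

By Beurling's theorem the motion hits $E$ with probability at least some $\kappa_1>0$ that depends only on the radii. Whatever value $\zeta$ has at that moment, the motion then reaches $\overline{\Delta(\rho/2)}$ twisted with probability at least $\omega(r_1)/2$. It stays twisted until it leaves $\Delta(\rho)$, which takes expected time $3\rho^2/8$. This proves the claim.

Fix an integer $N>100/(m^2\kappa)$. For large $d$ there are points $a_1,\ldots,a_N\in\Delta(\rho/2)$ with $z(a_l)=2\pi il/d$, so that $X(a_l)=1$. Let $Z_s$ be a planar Brownian motion started at $0$. Let $t^l_s$ be the maximal lift of $e^{dZ_s}$ through $X$ to $U\setminus\{X'=0\}$ that starts at $a_l$. The continuation of $z$ along this lift is $Z_s+2\pi il/d$.

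By conformal invariance, $t^l$ is a Brownian motion killed on $\partial U$, after a change of time. If $u$ is its own time, then $ds=|\zeta'|^2du$. On $\Delta(\rho)$ we have $|\zeta'|=|z'|\ge m$. So each lift is twisted for an expected $s$-time of at least $m^2\kappa$, and the sum over all lifts exceeds $100$.

If some lift is twisted at time $s$, then $\re Z\le4$ on $[0,s]$ and $\re Z_s\ge-1$. The expected measure of the set of such times is
$$
\int_{-1}^42\min(4,4-\xi)\,d\xi=24,
$$
the integrand being the Green function of linear Brownian motion killed at $4$. Since $100>4\cdot24$, with positive probability five lifts are twisted at the same time. For three of them the integer $d(\zeta-z)/2\pi i$ has the same sign. Distinct lifts never meet, so these three form the required path.
\end{proof}

\section{Proof of Theorem \ref{exotic}}

Put $\beta=b/2$. For $c\ge4$ let $\phi(x)=x+x^2/(2c)$. On $|z|<c/2$ it has the inverse
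$$
\psi(z)=c\bigl(\sqrt{1+2z/c}-1\bigr).
$$
We have $|\psi(z)|\le2|z|$, and $|\psi'|\le2$ on $|z|\le1$. For $|x|\le1$ we have $|\phi(x)|\le2|x|$ and $\psi(\phi(x))=x$. We use the automorphisms
\begin{equation}\label{map}
f(x,y)=\Bigl(e^{-3d}\bigl(e^{d\phi(x)}-1+\epsilon y\bigr),\ \beta x\Bigr),\qquad 0<\epsilon<1.
\end{equation}
For $|x|\le1$ the first component has modulus at most $e^{-d}(|x|+\epsilon|y|)$. So if $2e^{-d}\le\beta$, then $\|f(p)\|\le b\|p\|$ on $\B$, and
\begin{equation}\label{tube}
f\bigl(\{|x|\le1,\ |y|\le1/\epsilon\}\bigr)\subset\B .
\end{equation}

\subsection{One step}

\begin{proposition}\label{step}
Let $1\le R<R'$, $M=32R/(R'-R)$, $c=M+4$ and $M'>0$. Let $\mathcal F$ be a compact family of injective holomorphic maps $(x,y):\Delta\to\B$ with $x(0)=0$ and $x'(0)\ne0$. Suppose that no member of $\mathcal F$ is $(R,M)$-admissible. If $d$ is large enough, and $\epsilon$ is small enough depending on $d$, then no member of $f\circ\mathcal F$ is $(R',M')$-admissible.
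\end{proposition}

\begin{proof}
Let $r=(R+R')/2$ and $\mathcal Z=\{\phi\circ x:(x,y)\in\mathcal F\}$. Fix $d\ge d_0$ as in Lemma \ref{twist}, with $1+M'e^{3d}\le e^{4d}$. Write $p=e^{d\phi}$.

Suppose that the conclusion fails along a sequence $\epsilon_j\to0$, for maps $(x_j,y_j)\in\mathcal F$. Then $X_j=p(x_j)+\epsilon_jy_j$ extends to $\Delta(R')$ with $|X_j|\le e^{4d}$. Moreover $[x_j]$ extends to a holomorphic map $\chi_j:T(X_j)\to\CC\setminus\{0,1\}$. Passing to a subsequence, $(x_j,y_j)\to(x,y)\in\mathcal F$ and $X_j\to X$, where $X=p(x)$ on $\Delta$.

On any relatively compact part of $T(X)$, for large $j$, the equations $X_j(t^j_\nu)=X(t_\nu)$ define holomorphic functions $t_\nu^j\to t_\nu$. The functions $\chi_j(t^j_1,t^j_2,t^j_3)$ omit $0,1,\infty$. By Montel's theorem a subsequence converges to a holomorphic map $\chi$ from $T(X)$ to the Riemann sphere. On each component, $\chi$ either omits $0,1,\infty$ or is identically equal to one of them.

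We identify $\chi$ at two kinds of points of $T(X)\cap\Delta^3$.
\begin{enumerate}
\item[(a)] If $x(t_1),x(t_2),x(t_3)$ are distinct, then $\chi=[x]$.
\item[(b)] If $x(t_1)=x(t_2)=x(t_3)$, then $\chi=[y]$.
\end{enumerate}
Statement (a) is immediate. For (b), the equation $X_j(t^j_\nu)=X_j(t^j_1)$ gives
$$
\frac{x_j(t^j_\nu)-x_j(t^j_1)}{\epsilon_j}\longrightarrow-\frac{y(t_\nu)-y(t_1)}{p'(x(t_1))}.
$$
Here $p'(x(t_1))\ne0$, and the values $y(t_\nu)$ are distinct because $(x,y)$ is injective.

\medskip\noindent\emph{The function $X$ has no zero in $\Delta(r)$.} Otherwise take the path given by Lemma \ref{twist} for $z=\phi\circ x$. Let $\zeta$ be the continuation of $z$ along $t_1$; it is a local coordinate on $T(X)$ along the path. Near the start we have $z(t_\nu)=\zeta+e_\nu$, with distinct constants $e_\nu$. Near the end we have $z(t_\nu)=\zeta+e'_\nu$, where the constants $e_\nu'=e_\nu-2\pi ik_\nu/d$ are again distinct. Since $x=\psi(z)$, statement (a) shows that near the start
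$$
\chi=\frac{s_3-s_1}{s_2-s_1},\qquad s_\nu=\sqrt{\zeta+e_\nu+c/2}.
$$
Near the end the same formula holds with $e'_\nu$ in place of $e_\nu$. So these two algebraic functions of $\zeta$ are analytic continuations of each other.

For any choice of signs the $s_\nu$ are distinct, so the quotient has non-zero partial derivative in each $s_\nu$. Every branch of the first function is therefore ramified at exactly the three finite points $-c/2-e_\nu$. Likewise the second is ramified exactly at the points $-c/2-e'_\nu$. Hence $\sum e_\nu=\sum e'_\nu$. This contradicts $k_1+k_2+k_3\ne0$.

\medskip
Thus $z=\frac1d\log X$ extends holomorphically to $\Delta(r)$, with $z(0)=0$ and $\re z\le4$. By the Borel--Carath\'eodory inequality, $|z|\le8R/(r-R)=M/2<c/2$ on $\Delta(R)$. So $x=\psi(z)$ extends to $\Delta(R)$ with $|x|\le M$. On this disc $X=p(x)$ and $p'(x)\ne0$. It follows that $T(x)$, taken over $\Delta(R)$, is an open subset of $T(X)$.

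Consider a component of $T(x)$ that meets $\Delta^3$. By (b), the map $\chi$ extends $[y]$ on it, and therefore omits $0,1,\infty$. On the other components we take the constant $2$. This shows that $(x,y)$ is $(R,M)$-admissible, a contradiction.
\end{proof}

\subsection{The basin is not $\CC^2$}

Let $\mathcal G$ be the family of holomorphic maps $\gamma:\Delta\to\CC^2$ with $\gamma(0)=0$ and $\|\gamma'-(\frac12,0)\|\le\frac14$. It is compact, and its members are injective maps into $\B$. For $n\ge0$ put
$$
R_n=513-2^{9-n},\qquad M_n=\frac{32R_n}{R_{n+1}-R_n}.
$$
Then $R_0=1$, $M_0=1/8$, and $M_n\ge1$ for $n\ge1$. By the Cauchy estimate no member of $\mathcal G$ is $(R_0,M_0)$-admissible.

We choose maps $f_n$ of the form \eqref{map} inductively, with parameters $c_n=M_{n-1}+4$, $d_n$ and $\epsilon_n$. Let $\Lambda_n\ge n+2$ be a Lipschitz constant for $f(n)^{-1}$ on $P_2$, where $f(0)=\mathrm{id}$. We take first $d_n$ large and then $\epsilon_n$ small, so that the following hold.
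\begin{enumerate}
\item[(1)] $2e^{-d_n}\le\beta$, $\ d_n\ge\Lambda_{n-1}^2$ and $\epsilon_n\le\Lambda_{n-1}^{-n}$.
\item[(2)] For every $\gamma\in\mathcal G$, the first component of $f(n)\circ\gamma$ has non-zero derivative at $0$.
\item[(3)] No member of $f(n)\circ\mathcal G$ is $(R_n,M_n)$-admissible.
\end{enumerate}
Condition (2) holds for small $\epsilon_n$ by compactness. Condition (3) follows from Proposition \ref{step} with $\mathcal F=f(n-1)\circ\mathcal G$. The maps $f_n$ converge on $\B$ to the nilpotent map $(0,\beta x)$. Let $\Omega$ be their basin.

Suppose that $\Phi:\Omega\to\CC^2$ is biholomorphic. Polynomials are dense in the holomorphic functions on $\B\subset\Omega$, so $\Phi(\B)$ is Runge. By the Anders\'en--Lempert theorem there are automorphisms $\Psi_j\to\Phi$ on $\B$ with $\Psi_j(0)=\Phi(0)$. For large $j$,
$$
\gamma(t)=\Phi^{-1}\circ\Psi_j(t/2,0)
$$
is an injective entire curve in $\Omega$ whose restriction to $\Delta$ lies in $\mathcal G$. For large $n$ the injective map $f(n)\circ\gamma$ sends $\Delta(513)$ into $\B$. It is then $(R_n,M_n)$-admissible, contrary to (3). Hence $\Omega$ is not biholomorphic to $\CC^2$.

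\subsection{The basin is Oka}

We verify the convex approximation property, which characterizes Oka manifolds \cite{fr}. It requires that every holomorphic map $g$ into $\Omega$, defined near a compact convex set $K\subset\CC^m$, be a uniform limit on $K$ of entire maps into $\Omega$.

It suffices to approximate $g$ on $K$ by entire maps $G:\CC^m\to\CC^2$ with $G(L)\subset\Omega$, where $L\supset K$ is a given closed ball. Indeed, one can then repeat this on an exhausting sequence of balls, with rapidly decreasing errors. The idea of replacing $f(n)\circ g$ by polynomials comes from \cite{survey,fw}.

Enlarging $K$, we may assume that it has interior points. Choose compact convex sets with $K\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$, such that $g$ is defined near $K_2$. Let $(K',K'')$ be $(K,K_1)$ or $(K_1,K_2)$. The Bernstein--Walsh--Siciak theorem \cite{si} gives polynomial approximation on $K'$ at a geometric rate in the degree, with geometric growth on $L$. So there are constants $C,q$ with the following property.

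\medskip\noindent
$(*)$ If $h$ is holomorphic near $K''$, $|h|\le1$ on $K''$ and $0<\tau<1$, then some polynomial $P$ satisfies $|P-h|\le\tau$ on $K'$ and $|P|\le C\tau^{-q}$ on $L$.
\medskip

Let $n$ be large, and write $d,\epsilon,\phi,\psi$ for the data of $f_n$. Put $(x,y)=f(n-1)\circ g$. Then $|x|,|y|\le r$ on $K_2$, where $r=r_n\to0$. The function $H=e^{d\phi(x)}+\epsilon y$ satisfies $|H|\le2e^{2dr}$ on $K_2$. By $(*)$ there is a polynomial $P$ with
$$
|P-H|\le\tfrac12e^{-2dr}\ \text{ on }K_1,\qquad |P|\le2e^{2dr}C(4e^{4dr})^q\le e^d\ \text{ on }L .
$$
Since $|e^{d\phi(x)}|\ge e^{-2dr}$, we have $P-\epsilon y=e^{d\phi(x)}(1+\delta)$ with $|\delta|\le1/2$ on $K_1$. The function
$$
\tilde x=\psi\bigl(\phi(x)+\tfrac1d\log(1+\delta)\bigr)
$$
is holomorphic near $K_1$. On $K_1$ it satisfies $|\tilde x-x|\le2/d$ and
$$
f_n(\tilde x,y)=\bigl(e^{-3d}(P-1),\ \beta\tilde x\bigr).
$$
By $(*)$ again there is a polynomial $Q$ with $|Q-\tilde x|\le\Lambda_n^{-2}$ on $K$ and $|Q|\le C\Lambda_n^{2q}$ on $L$. By (1), this bound is at most $1/\epsilon_{n+1}$ for large $n$. Define
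$$
G=f(n)^{-1}\bigl(e^{-3d}(P-1),\ \beta Q\bigr).
$$
By \eqref{tube}, the map $f(n+1)\circ G$ sends $L$ into $\B$. Hence $G(L)\subset\Omega$. On $K$ we have
\begin{align*}
\|G-g\|&\le\|G-f(n-1)^{-1}(\tilde x,y)\|+\|f(n-1)^{-1}(\tilde x,y)-g\|\\
&\le\frac1{\Lambda_n}+\frac{2\Lambda_{n-1}}{d_n}\le\frac1{\Lambda_n}+\frac2{\Lambda_{n-1}},
\end{align*}
which tends to zero. So $\Omega$ is Oka, and Theorem \ref{exotic} is proved. \qed

\end{document}
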